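\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dx}{\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Dyson's error-correction problem]{Dyson's error-correction problem for random matrix eigenvalues: a phase transition at $\beta=2$}
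\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dyson asked whether missing and spurious levels can be identified in an imperfectly observed random matrix spectrum. We answer this question for errors occurring at a small rate $\eps$, in the circular $\beta$-ensembles and the $\Sine$ processes, for every $\beta>0$. For $\beta>2$, an explicit local decoder locates almost all errors up to a distance which may grow arbitrarily slowly. For $\beta<2$, no decoder locates a positive fraction of the errors up to a distance $o(1/\eps)$. For $\beta=2$, the largest fraction which can be located up to a distance $\eps^{-a}$ tends to $\frac2\pi\arcsin\sqrt a$. We also show that a single error can be detected reliably if and only if $\beta\geq2$. For $\frac12\leq\beta\leq 8$, $\beta\ne2$, we compute the optimal exponent for locating a single missing level.
\end{abstract}

\maketitle

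\section{Introduction}

\subsection{Background and motivation}
The eigenvalues of a large random matrix form a very regular point process, in which logarithmic repulsion ties the position of each point to all the others. They are the standard model for nuclear resonances and other chaotic spectra. A measured spectrum, however, contains errors: the detector overlooks some levels and records others which do not belong to the sequence. In a lecture of 2002, Dyson \cite{Dyson02} asked whether the regularity of the spectrum can serve as an error-correcting code, so that these errors can be identified from the corrupted list alone. We follow the account of his question in \cite{CG}.

\medskip

The problem has a long experimental history. Dyson and Mehta \cite{DM} designed statistics which are sensitive to such errors. Dyson's $F$-statistic, which sums a logarithmic test function over the levels near a given energy, was used to look for individual errors in neutron resonance data \cite{LCR}. Most later work estimates the proportion of missing levels instead, see e.g.\ \cite{BP,CMM,MS}.

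\medskip

On the mathematical side, Dyson's question led Claeys and Glesner \cite{CG} to construct the conditional law of the unobserved points of a determinantal process, given a random thinning of it. They proved that for the sine process, among others, the observed points determine the number of unobserved ones. This refines number rigidity \cite{GP}, which holds in the bulk for every $\beta>0$ \cite{CN,DHLM}. For perturbed lattices, Peres and Sly \cite{PS} found a phase transition in the detectability of one deleted point. These results count the errors without locating them, and the count is simply infinite when errors have positive density in an infinite spectrum. To our knowledge, neither a decoder with a proven guarantee nor a bound valid for all decoders has been available for Dyson's problem.

\medskip

The aims of this paper are:
\begin{enumerate}
\item to construct an explicit decoder for missing and spurious levels of small positive density;
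\item to prove matching bounds for all decoders, which give different answers in the three symmetry classes $\beta=1,2,4$;
\item to find the threshold for detecting one error, and the optimal exponents for locating one missing level.
\end{enumerate}

\subsection{Imperfect detectors: generalities and main examples}
Fix $\beta>0$. We measure distances in units of the mean spacing, so we work on the circle $\T=\R/N\Z$, and $|x|$ denotes the distance from $x\in\T$ to $0$. The circular $\beta$-ensemble $\PP_n$ with $n$ points on $\T$ is the probability measure
\begin{equation}\label{cbe}
\frac1{\mathcal Z_n}\prod_{j<k}\big|e^{2\pi ix_j/N}-e^{2\pi ix_k/N}\big|^\beta\prod_{j=1}^n\frac{\dx x_j}{N},\qquad \mathcal Z_n=\frac{\Gamma(1+\beta n/2)}{\Gamma(1+\beta/2)^n},
\end{equation}
see \cite{Forrester}. The true spectrum $\xi$ has law $\PP_N$, and hence intensity one.

\begin{example}\textbf{Dyson's ensembles.}
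For $\beta=1,2,4$, \eqref{cbe} is the eigenvalue law of the circular orthogonal, unitary and symplectic ensemble. The case $\beta=1$ is the one relevant for nuclear spectra.
\end{example}

\begin{example}\textbf{The $\Sine$ process.}
As $N\to\infty$, the periodic lift of $\xi$ to $\R$ converges in law, for the vague topology, to the stationary $\Sine$ process of intensity one \cite{KS}. We include this process as the case $N=\infty$, $\T=\R$. For $\beta=1,2,4$ it is also the bulk limit of the GOE, GUE and GSE.
\end{example}

Fix $p_+,p_-\geq0$ with $p_++p_-=1$, and let $\eps>0$ be small. The detector misses each level independently with probability $p_+\eps$, and we write $E_+$ for the set of missing levels. It also records an independent Poisson process $E_-$ of spurious levels, with intensity $p_-\eps$. We observe only
\[\omega=(\xi\setminus E_+)\cup E_-.\]
The task is to find the errors in a window $[0,\ell)$, where $1/\eps\leq\ell\leq N$ and $\ell<\infty$. This window contains $\eps\ell$ errors on average, and it may be the whole circle.

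\begin{definition}
A \emph{decoder} is a measurable, possibly randomized, map from $\omega$ to a pair of finite sets $D_+,D_-\subset\T$, whose elements we call \emph{flags}. It may depend on all parameters and on all of $\omega$. An error $x\in E_\sigma$, $\sigma=\pm$, is \emph{found at resolution $R\geq1$} if $\dist(x,D_\sigma)\leq R$. We set
\[\Phi=\Phi(N,\ell,\eps,R)=\frac1{\eps\ell}\,\sup\ \E\,\#\{\text{errors in $[0,\ell)$ found at resolution $R$}\},\]
where the supremum is over all decoders with $\E(|D_+|+|D_-|)\leq\eps\ell$.
\end{definition}

Thus a decoder may raise as many flags as there are errors on average, and $\Phi\in[0,1]$ is the best fraction of errors that it can find. Equally spaced flags, placed without looking at the data, already find a positive fraction when $R$ is of order $1/\eps$.

\begin{example}\textbf{Conditional ensembles.}
If $\beta=2$ and $p_-=0$, the law of $E_+$ given $\omega$ is the ensemble $\PP^\theta_{|\mathbf v}$ of \cite{CG}, with $\theta\equiv1-\eps$ and $\mathbf v=\omega$. Then $\Phi$ measures how concentrated its one-point function is.
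\end{example}

\subsection{Locating the errors: informal description and statement of results}
Consider the logarithmic potential of the spectrum at a point $x$, smoothed on scale $e^t$. As a function of $t$, it behaves like a Brownian motion with variance $1/\beta$ per unit time. An error at $x$ adds a drift of size one, so the log-likelihood ratio in favour of an error grows at rate $\beta/2$. The logarithm of the number of competing positions grows at rate $1$. The two rates balance at $\beta=2$, where the outcome is decided by the position of a Brownian maximum. Our main result makes this precise.

\begin{theorem}\label{thm:main}
Let $\eps\to0$ along any sequence of parameters with $1/\eps\leq\ell\leq N\leq\infty$, $\ell<\infty$ and $R\geq1$.
\begin{enumerate}
\item If $\beta>2$ and $R\to\infty$, however slowly, then $\Phi\to1$.
\item If $\beta=2$ and $\log R/\log(1/\eps)\to a\in[0,1]$, then $\Phi\to\frac2\pi\arcsin\sqrt a$.
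\item If $\beta<2$ and $\eps R\to0$, then $\Phi\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the symplectic class, almost all errors can therefore be located on the scale of the level spacing. In the orthogonal class, the resolution of a blind guess cannot be improved in order of magnitude. In the unitary class, one half of the errors, and no more, can be located within $\eps^{-1/2}$ spacings. The upper bounds in (2) and (3) persist if the decoder may use any fixed multiple of $\eps\ell$ flags and need not tell the two types of error apart.
\end{remark}

\begin{remark}\label{rem:univ}
The decoder which achieves (1) and (2) is a multi-scale test built from logarithmic statistics, in the spirit of Dyson's $F$-statistic. It does not depend on $N$ or $p_\pm$, and it uses only levels within distance $\eps^{-3}$ of the window. The lower bounds therefore hold for every sequence of spectra converging in law to $\Sine$, such as the unfolded bulk of the GUE or GSE, if the dimension tends to infinity before $\eps\to0$. We prove the upper bounds for the circular ensembles and for $\Sine$ only.
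\end{remark}

The decoder is constructed in Section \ref{sec:decoder}, and the upper bounds are proved in Section \ref{sec:converse}.

\subsection{Detection of a single error}
Let $N<\infty$, and identify signs with $\pm1$. We write $\PP_x^+$ for the law of $\zeta=\xi\setminus\{x\}$, where $\xi$ has law $\PP_N$ conditioned on $x_1=x$. We write $\PP^-_x$ for the law of $\zeta=\xi\cup\{x\}$, where $\xi$ has law $\PP_N$. Then $\PP^\sigma=\frac1N\int_\T\PP^\sigma_x\dx x$ describes a spectrum with one error at an unknown position. It has $N-\sigma$ points, and we ask whether it can be told apart from a correct spectrum with that number of points.

\begin{theorem}\label{thm:detect}
For either sign $\sigma$, the total variation distance between $\PP^\sigma$ and $\PP_{N-\sigma}$ tends to $1$ as $N\to\infty$ if $\beta\geq2$, and stays bounded away from $1$ if $\beta<2$.
\end{theorem}

\begin{remark}
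The conditional density of one missing level is proportional to the $\beta$-th power of the modulus of the observed characteristic polynomial. Such powers converge to Gaussian multiplicative chaos in the subcritical phase \cite{NSW,LN}, which for this power is $\beta<2$. The case $\sigma=+$, $\beta<2$ of Theorem \ref{thm:detect} can be deduced from \cite[Theorem 1]{LN}. Related properties of the limiting entire function govern the Paley--Wiener excess of the sine and $\Sine$ processes \cite{Bufetov,BSZ}. We use no results on chaos. Our proofs rest on first moments and on size-biasing, an idea familiar from \cite{LPP}.
\end{remark}

\subsection{Error exponents}
Let $x$ be uniform on $\T$ and let $\zeta$ have law $\PP_x^+$. Write $q_N(R)$ for the largest probability with which an estimator $\hat x(\zeta)$ satisfies $|\hat x-x|\leq R$.

\begin{theorem}\label{thm:exp}
Let $\kappa=\big(1-\sqrt{\beta/2}\big)^2$.
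\begin{enumerate}
\item If $\frac12\leq\beta<2$, $R\geq 1$ and $N/R\to\infty$, then $q_N(R)=(R/N)^{\kappa+o(1)}$.
\item If $2<\beta\leq8$, $R\to\infty$ and $R\leq\sqrt N$, then $1-q_N(R)=R^{-\kappa+o(1)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have $\kappa=\frac32-\sqrt2$ for $\beta=1$ and $\kappa=3-2\sqrt2$ for $\beta=4$. The exponent in (2) is the reliability function of orthogonal signals in white Gaussian noise, at rate $1$ and capacity $\beta/2$ \cite[Chapter 8]{Gallager}. Dyson's analogy with coding thus holds even at the level of error exponents.
\end{remark}

Theorems \ref{thm:detect} and \ref{thm:exp} are proved in Section \ref{sec:exp}.

\section{Exponential moments of the logarithmic potential}

\subsection{Preliminaries}
Except in Section \ref{sec:infinite}, $N$ is finite and large. Constants, including those in $O(\cdot)$ and $\asymp$, depend only on $\beta$ and on fixed bounds for the exponents that we use. We write $I(x,r)=\{y\in\T:|y-x|\leq r\}$. For a configuration $\xi$ on $\T$ and $r\geq0$, define
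\[g(x,r)=-\log\big|1-e^{2\pi(ix-r)/N}\big|,\qquad V_\xi(x,r)=-\sum_{y\in\xi}g(x-y,r).\]
Since $e^{-g(x,r)}=2e^{-\pi r/N}|\sin(\pi(x+ir)/N)|$, we have
\begin{equation}\label{g}
g(x,r)=\log\frac{N}{|x|+r}+O(1),\qquad 0\leq r\leq 8N.
\end{equation}
Let $\tilde\xi$ be the periodic lift of $\xi$ to $\R$. For $0\leq r\leq r'$, the product formula for the sine gives
\begin{equation}\label{vertical}
V_\xi(x,r)-V_\xi(x,r')=\pi(r'-r)\frac{|\xi|}N-\sum_{y\in\tilde\xi}\phi_{r,r'}(y-x),
\end{equation}
where
\[0\leq\phi_{r,r'}(u):=\frac12\log\frac{u^2+r'^2}{u^2+r^2}\leq\frac{r'^2}{2u^2}.\]

\subsection{A Gaussian estimate down to the level spacing}
The next estimate is proved by the loop equation method \cite{Johansson,Lambert}. The a priori bound in its proof follows an idea of \cite{BMP}. See \cite{AN,BSZ,CMNN} for closely related estimates. We give a full proof because we need uniformity in all scales, also when one point is held fixed.

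\begin{proposition}\label{prop:laplace}
Let $|n-N|\leq1$, and let $\E$ be the expectation under $\PP_n$, or under $\PP_n$ conditioned on the value of $x_1$. In the latter case $x_1$ still belongs to $\xi$. For finitely many $y_a\in\T$, $r_a\geq1$ and $\lambda_a\in\R$ with $\sum_a|\lambda_a|\leq\Lambda$,
\[\Big|\log\E\, e^{\sum_a\lambda_aV_\xi(y_a,r_a)}-\frac1{2\beta}\sum_{a,b}\lambda_a\lambda_b\,g(y_a-y_b,r_a+r_b)\Big|\leq C_{\beta,\Lambda}\sum_a|\lambda_a|.\]
\end{proposition}

\begin{proof}
Put $\theta_j=2\pi x_j/N$. Fix $\delta\in[1/N,1/2]$ and points $z_a\in\mathbb C$ with $|z_a|\leq1-\delta$. Let $\langle\cdot\rangle$ be the expectation biased by $\exp\sum_jf(\theta_j)$, where $f(\theta)=\sum_a\lambda_a\log|1-z_ae^{-i\theta}|$, and let $\|\cdot\|$ be its $L^2$ norm. For $|z|<1$, set
\[h_z(\theta)=\frac{e^{i\theta}+z}{e^{i\theta}-z},\qquad \Sigma(z)=\sum_jh_z(\theta_j),\qquad M=\Sigma-n,\qquad Q=\Sigma^2-n^2.\]
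Note that $\re h_z=(1-|z|^2)/|e^{i\theta}-z|^2>0$ and $f'=-\frac12\sum_a\lambda_a\im h_{z_a}$. With $h_j=h_z(\theta_j)$, we have
\[h_j'=\tfrac i2(1-h_j^2),\qquad (h_j-h_k)\cot\tfrac{\theta_j-\theta_k}2=i(1-h_jh_k).\]
Let $\iota=1$ in the conditioned case and $\iota=0$ otherwise. Integration by parts along the vector field $(h_j-\iota h_1)_j$ gives, for smooth $F(\theta_1,\dots,\theta_n)$,
\begin{equation}\label{loop}
\frac{i\beta}4\langle QF\rangle=\langle YF\rangle+\Big\langle\sum_j(h_j-\iota h_1)\partial_jF\Big\rangle,
\end{equation}
where
\[Y=\Big(1-\frac\beta2\Big)\sum_jh_j'-\iota h_1'+\sum_j(h_j-\iota h_1)f'(\theta_j).\]

\emph{A priori bound.} Let $A$ be the supremum of $\|\Sigma(z)\|$ over $|z|\leq1-\delta/2$, which is finite. For such $z$,
\[|h_j|\leq \frac C\delta,\qquad\sum_j\big(|h_j|^2+|h_j'|\big)\leq\frac C\delta\re\Sigma(z).\]
Moreover $\sum_jf'(\theta_j)=-\frac12\sum_a\lambda_a\im\Sigma(z_a)$. Together with $2|h_zh_{z_a}|\leq|h_z|^2+|h_{z_a}|^2$, this gives $\|Y\|\leq CA/\delta$. Take $F=\overline Q$ in \eqref{loop}. Since $|\partial_jF|=2|\Sigma||h_j'|$, we get
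\[\|Q\|^2\leq C\|Q\|A/\delta+CA^2/\delta^2,\]
and so $\|Q\|\leq CA/\delta$. Then $A^2\leq n^2+CAN$, so that $A\leq CN$. As $Q=M(\Sigma+n)$ and $|\Sigma+n|\geq n$, we conclude that
\begin{equation}\label{apriori}
\|M(z)\|\leq C/\delta\quad\text{for }|z|\leq1-\delta/2,\qquad\|M'(z)\|\leq C/\delta^2\quad\text{for }|z|\leq1-\delta,
\end{equation}
where the second bound follows from Cauchy's formula.

\emph{The mean of $M$.} Let $|z|,|w|\leq1-\delta$. The identities
\[h_zh_w=1+\frac{z+w}{z-w}(h_z-h_w),\qquad h_z\overline{h_w}=-1+\frac{1+z\bar w}{1-z\bar w}\big(h_z+\overline{h_w}\big)\]
and \eqref{apriori} show that
\[\Big\langle\sum_j\big(h_zh_w-h_z\overline{h_w}\big)(\theta_j)\Big\rangle=-4n\frac{z\bar w}{1-z\bar w}+O(\delta^{-2}).\]
We use this for $\sum_jh_jf'(\theta_j)$, with $f'=\frac i4\sum_a\lambda_a(h_{z_a}-\overline{h_{z_a}})$. The other terms of $\langle Y\rangle$ are $O(\delta^{-2})$, because $\sum_jh_j'=-izM'(z)$, $|h_1'|\leq C\delta^{-2}$ and $\im\Sigma=\im M$. Since $Q=2nM+M^2$, equation \eqref{loop} with $F=1$ yields
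\begin{equation}\label{mean}
\langle M(z)\rangle=-\frac2\beta\sum_b\lambda_b\frac{z\bar z_b}{1-z\bar z_b}+O\Big(\frac{|z|}{N\delta^2}\Big).
\end{equation}
The factor $|z|$ comes from Schwarz's lemma, as the error is analytic and vanishes at $0$.

\emph{Integration.} Let $w_a=e^{2\pi(iy_a-r_a)/N}$, so that $|w_a|\leq1-1/N$. For $0\leq s\leq1$, let $G(s)=\log\E\exp\sum_jf(\theta_j)$ with $z_a=sw_a$. Then $G(0)=0$ and $G'(s)=-\frac1{2s}\sum_a\lambda_a\re\langle M(sw_a)\rangle$. Apply \eqref{mean} with $\delta=\delta_s=\min\{\frac12,1-s+s/N\}$. The main term integrates to $-\frac1{2\beta}\sum_{a,b}\lambda_a\lambda_b\log|1-w_a\bar w_b|$. The error is at most $C\sum_a|\lambda_a|\int_0^1\frac{\dx s}{N\delta_s^2}\leq C\sum_a|\lambda_a|$.
\end{proof}

\begin{remark}\label{rem:count}
By \eqref{vertical}, the number of points in $I(y,1)$ is at most $C(1+|V_\xi(y,1)-V_\xi(y,2)|)$. Its moments are therefore bounded uniformly in $y$ and $N$, under each law in Proposition \ref{prop:laplace}.
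\end{remark}

\section{Spectra with a single error}\label{sec:single}

\subsection{The evidence for an error}
Under $\PP_x^\sigma$, we have
\begin{equation}\label{shift}
V_\zeta(y,r)=V_\xi(y,r)+\sigma g(y-x,r),
\end{equation}
and Proposition \ref{prop:laplace} applies to $\xi$. From now on, scales $s,t,S,T$ are integers in $[0,\log N+1]$. For a configuration $\zeta$ and $s\leq t$, define
\[m^\sigma(y,t)=e^t\Big(\frac{e^t}N\Big)^{\beta/2}e^{\sigma\beta V_\zeta(y,e^t)},\qquad Z^\sigma(y;s,t)=\log\frac{m^\sigma(y,s)}{m^\sigma(y,t)}.\]
We will see that $m^\sigma(y,t)$ approximates the likelihood of an error at distance of order $e^t$ from $y$. For $x\in\R$ we write $c_t(x)=e^t\lfloor x/e^t\rfloor$.

\begin{lemma}\label{lem:Z}
Let $\lambda$ lie in a bounded set, let $|n-N|\leq1$, and put $\psi(\lambda)=\frac\beta2\lambda^2-(1+\frac\beta2)\lambda$, so that $\psi(1)=-1$. Then
\begin{align}
&\E_n\,m^\sigma(y,t)\asymp e^t,\qquad \E_n\,e^{\lambda Z^\sigma(y;s,t)}\asymp e^{\psi(\lambda)(t-s)},\label{null}\\
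&\E_x^\sigma\,e^{\lambda Z^{\sigma'}(y;s,t)}\asymp e^{\psi(\lambda)(t-s)}\Big(\frac{|y-x|+e^t}{|y-x|+e^s}\Big)^{\lambda\beta\sigma\sigma'},\label{alt}\\
&\E_x^\sigma\big(m^\sigma(y,t)/m^\sigma(x,t)\big)^{\pm1}\leq C\qquad\text{if }|y-x|\leq e^t.\label{move}
\end{align}
If $\beta=2$, set $X_t=-Z^\sigma(x;0,t)$ and interpolate linearly. As $T\to\infty$, the process $(X_{uT}/\sqrt{2T})_{0\leq u\leq1}$ converges in law under $\PP^\sigma_x$ to a standard Brownian motion $W$.
\end{lemma}

\begin{proof}
By \eqref{g}, $g(y-y',e^s+e^t)=\log N-\max(s,t)+O(1)$ whenever $|y-y'|\leq Ce^{\max(s,t)}$. Inserting this and \eqref{shift} in Proposition \ref{prop:laplace} gives \eqref{null}--\eqref{move}. For $\beta=2$ and fixed $\lambda_i$, it gives in the same way
\[\log\E_x^\sigma\exp\Big(\sum_i\frac{\lambda_iX_{t_i}}{\sqrt{2T}}\Big)=\frac1{2T}\sum_{i,j}\lambda_i\lambda_j\min(t_i,t_j)+O(T^{-1/2}).\]
Hence the finite dimensional distributions converge. Taking $\lambda=\pm(t-s)^{-1/2}$ in \eqref{alt} gives $\E^\sigma_x|X_t-X_s|^4\leq C(t-s)^2$, which implies tightness.
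\end{proof}

We recall L\'evy's arcsine law: $W$ attains its maximum on $[0,1]$ at an a.s.\ unique time, which lies in $[0,a]$ with probability $\frac2\pi\arcsin\sqrt a$.

\subsection{The likelihood measure}
Let $k_n=\E_ne^{\beta V_\xi(0,0)}=\mathcal Z_{n+1}/\mathcal Z_n\asymp n^{\beta/2}$. It follows directly from \eqref{cbe} that for $F\geq0$,
\begin{equation}\label{gnz}
\E_{n+1}\sum_{y\in\xi}F(y,\xi\setminus\{y\})=\frac{n+1}{Nk_n}\int_\T\E_n\big[e^{\beta V_\xi(y,0)}F(y,\xi)\big]\dx y.
\end{equation}
For a configuration $\zeta$, define the measures
\[\mu^+(\dx y)=\frac{e^{\beta V_\zeta(y,0)}}{k_{N-1}}\dx y,\qquad\mu^-=\frac{Nk_N}{N+1}\sum_{y\in\zeta}e^{-\beta V_{\zeta\setminus\{y\}}(y,0)}\delta_y.\]
By \eqref{cbe} for $\sigma=+$ and by \eqref{gnz} for $\sigma=-$,
\begin{equation}\label{plant}
\int_\T\E_x^\sigma F(x,\zeta)\,\dx x=\E_{N-\sigma}\int_\T F(x,\zeta)\,\mu^\sigma(\dx x).
\end{equation}
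By \eqref{vertical}, $V_\zeta(y,0)\leq V_\zeta(y,1)+\pi$ if $|\zeta|\leq N$, so that
\begin{equation}\label{dom}
\mu^+(\dx y)\leq CN^{-\beta/2}e^{\beta V_\zeta(y,1)}\dx y.
\end{equation}
Given $x$, let $A_0=I(x,1)$ and $A_s=I(x,e^s)\setminus I(x,e^{s-1})$ for $s\geq1$. Tightness below is always uniform in $N$, $x$ and the scales.

\begin{lemma}\label{lem:mass}
We have $\E^\sigma_x[\mu^\sigma(A_s)/m^\sigma(x,s)]\leq C$ for $s\geq1$, and $\mu^\sigma(A_0)/m^\sigma(x,0)$ is tight under $\PP_x^\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma=+$, $s\geq0$ and $y\in A_s$. Proposition \ref{prop:laplace} and \eqref{shift} give $\E^+_xe^{\beta V_\zeta(y,1)-\beta V_\zeta(x,e^s)}\asymp e^{\beta s/2}$. By \eqref{dom}, the expectation in the lemma is bounded, for $s=0$ as well.

Let $\sigma=-$ and $A\subset I(x,e^s)\setminus\{x\}$. For $y\in\xi$ we have $V_{\zeta\setminus\{y\}}(y,0)=V_{\xi\setminus\{y\}}(y,0)-g(y-x,0)$. Hence \eqref{gnz} with $n=N-1$ gives
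\[\E_x^-\frac{\mu^-(A)}{m^-(x,s)}\asymp e^{-s}\Big(\frac N{e^s}\Big)^{\beta/2}\int_Ae^{\beta g(y-x,0)}\,\E_{N-1}e^{\beta V_{\xi\cup\{x,y\}}(x,e^s)}\dx y.\]
By \eqref{g} and Proposition \ref{prop:laplace}, the last expectation is of order $(N/e^s)^{\beta/2-2\beta}$. Therefore
\begin{equation}\label{near}
\E_x^-\frac{\mu^-(A)}{m^-(x,s)}\asymp e^{-s}\int_A\Big(\frac{e^s}{|y-x|}\Big)^\beta\dx y,
\end{equation}
which proves the claim for $s\geq1$. With probability at least $1-2u$, $\xi$ has no point in $I(x,u)$. Applying \eqref{near} to $A_0\setminus I(x,u)$, we see that $\mu^-(A_0\setminus\{x\})/m^-(x,0)$ is tight. Finally, by \eqref{vertical},
\[\frac{\mu^-(\{x\})}{m^-(x,0)}\asymp\exp\Big(\beta\sum_{y\in\tilde\xi}\phi_{0,1}(y-x)\Big),\]
and the non-negative sum has mean $\int_\R\phi_{0,1}=\pi$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $\beta<2$ and $\gamma=\frac13(1-\frac\beta2)$. Under $\PP^\sigma_x$, the variables $e^{\gamma(T-S)}\mu^\sigma(I(x,e^S))/m^\sigma(x,T)$, $S\leq T$, are tight.
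\end{lemma}

\begin{proof}
By \eqref{alt} with $\lambda=\gamma/\beta$ and Markov's inequality,
\[\PP_x^\sigma\big(m^\sigma(x,s)>Ke^{-2\gamma(T-s)}m^\sigma(x,T)\big)\leq CK^{-\gamma/\beta}e^{-\gamma^2(T-s)/(2\beta)}.\]
This is summable over $s\leq T$. By Lemma \ref{lem:mass}, also $\mu^\sigma(A_s)\leq Ke^{\gamma(T-s)}m^\sigma(x,s)$ for all $s\leq T$, with probability close to one if $K$ is large. Multiply the two bounds and sum over $s\leq S$.
\end{proof}

\subsection{Adding the other errors}
We enlarge $\PP^\sigma_x$ as follows. Given $\zeta$, delete each of its points other than $x$ with probability $p_+\eps$, and add an independent Poisson process of intensity $p_-\eps$. Call the result $\omega$, and let $E'$ be the set of these further errors. By the Campbell--Mecke formula, the model of Theorem \ref{thm:main} satisfies
\begin{equation}\label{campbell}
\E\sum_{x\in E_\sigma}F(x,\omega)=p_\sigma\eps\int\E_x^\sigma F(x,\omega)\,\dx x,\qquad F\geq0.
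\end{equation}
The same formula holds for the lifts to $\R$.

\section{Construction of the decoder}\label{sec:decoder}

\subsection{Definition}
In this section, configurations are lifted to $\R$. We assume either that $\beta>2$ and $R\to\infty$, or that $\beta=2$ and $0<a<1$. We choose scales $S\leq T$ and thresholds $K_t$ as follows. If $\beta>2$, put $\gamma=\frac12(\frac\beta2-1)$ and
\[T=\Big\lfloor\frac{\log(1/\eps)}{1+\gamma/4}\Big\rfloor,\qquad S=\lfloor\min(\log R,T/2)\rfloor,\qquad K_t=\gamma t.\]
If $\beta=2$, put
\[T=\lfloor\log(1/\eps)-\log\log(1/\eps)\rfloor,\qquad S=\lfloor\log R\rfloor,\qquad K_t=T^{1/3}.\]
Let $L=e^T$ and $\eta=\eps L$. Then $\eta\asymp e^{-\gamma T/4}$ in the first case and $\eta\asymp1/T$ in the second. In both cases $e^S\leq R$, $S\to\infty$, $T-S\to\infty$, and
\begin{equation}\label{param}
\eta\to0,\qquad S\sum_{t=S}^Te^{-K_t}\to0,\qquad Te^{-K_T/2}=o(\eta).
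\end{equation}
In view of \eqref{vertical}, a local substitute for $Z^\sigma$ is
\[\widehat Z^\sigma(c;s,t)=\sigma\beta\Big(\pi(e^t-e^s)-\sum_{y\in\omega,\ |y-c|\leq\eps^{-3}}\phi_{e^s,e^t}(y-c)\Big)-\Big(1+\frac\beta2\Big)(t-s).\]
Let $U$ be an independent uniform variable on $[0,1]$, which only serves to avoid ties. We say that $c$ is an \emph{alarm of sign $\sigma$} if there is an $s\leq S$ with $c\in e^s\Z$ and
\[\widehat Z^\sigma(c;s,t)\geq K_t+U\qquad\text{for all }S\leq t\leq T.\]
The \emph{blocks} are the intervals $[jL,(j+1)L)$, $j\in\Z$, contained in $[0,\ell)$. In each block which contains an alarm, the decoder flags the leftmost alarm with its sign, choosing $+$ if it has both.

\begin{proposition}\label{prop:decoder}
Let $q=1$ if $\beta>2$, and $q=\frac2\pi\arcsin\sqrt a$ if $\beta=2$. On average, this decoder raises at most $(1+o(1))\eps\ell$ flags and finds at least $(q-o(1))\eps\ell$ errors in $[0,\ell)$ at resolution $R$.
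\end{proposition}

Returning no flags at all with a suitable probability $o(1)$, we meet the constraint in the definition of $\Phi$. Hence Proposition \ref{prop:decoder} proves the lower bounds in Theorem \ref{thm:main} for finite $N$. The case $a=0$ is trivial, and $a=1$ follows from monotonicity in $R$.

\subsection{The influence of distant errors}
The next lemma applies under $\PP_x^\sigma$. It also applies in the original model, with $\zeta=\xi$, $E'=E_+\cup E_-$ and any $x\in\R$.

\begin{lemma}\label{lem:far}
The probability that $E'$ has a point within $6L$ of $x$ is $O(\eta)$. There is a random variable $\Psi\geq0$ with $\E\Psi=O(\eta)$ such that the following holds for $\rho\in\{L,3L\}$. If $E'$ has no point within $2\rho$ of $x$, then
\[|\widehat Z^\pm(c;s,t)-Z^\pm(c;s,t)|\leq C(1+\Psi)\qquad\text{for all }|c-x|\leq\rho,\ s\leq t\leq T,\]
where $Z^\pm$ is computed from $\zeta$.
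\end{lemma}

\begin{proof}
By Remark \ref{rem:count}, every unit interval contains on average $O(1)$ points of $\zeta$ and $O(\eps)$ points of $E'$. This gives the first claim. It also shows that
\[\Psi=\sum_{y\in E',\ |y-x|>L}\frac{L^2}{|y-x|^2}+\sum_{y\in\zeta,\ |y-x|>\eps^{-3}/2}\frac{L^2}{|y-x|^2}\]
has mean $O(\eps L+\eps^3L^2)=O(\eta)$. By \eqref{vertical}, $|\widehat Z^\pm-Z^\pm|/\beta$ is at most $\pi L/N$ plus the sum of $\phi_{e^s,e^t}(y-c)$ over $y\in E'$ and over $y\in\zeta$ with $|y-c|>\eps^{-3}$. Each such $y$ occurs in $\Psi$ and satisfies $|y-c|\geq|y-x|/2$, so its term is at most $2L^2/|y-x|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decoder}}
\emph{Step 1: blocks far from all errors.}
Let $x$ be the midpoint of a block, and apply Lemma \ref{lem:far} in the original model with $\rho=L$. Since $K_T\to\infty$, Markov's inequality shows that $C(1+\Psi)\leq K_T/2$ outside an event of probability $o(\eta)$. Suppose that this inequality holds, that no error lies within $2L$ of $x$, and that the block contains an alarm. Then $Z^{\sigma'}(c;s,T)\geq K_T/2$ for some sign $\sigma'$, some $s\leq S$, and one of the $O(e^{T-s})$ points $c\in e^s\Z$ in the block. By \eqref{null} with $\lambda=1$, this has probability $O(Te^{-K_T/2})=o(\eta)$. There are at most $\ell/L$ blocks. So the blocks with no error within $2L$ of their midpoint receive $o(\eps\ell)$ flags on average.

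\medskip

\emph{Step 2: false alarms near an error.}
Call an error $x$ of sign $\sigma$ \emph{clean} if every alarm within $3L$ of $x$ has sign $\sigma$ only, and lies within $e^S$ of $x$. We claim that $\PP^\sigma_x(x\text{ is clean})\to1$. By Lemma \ref{lem:far} with $\rho=3L$, we may assume, outside an event of probability $O(\eta)$, that
\begin{equation}\label{close}
|\widehat Z^\pm(c;s,t)-Z^\pm(c;s,t)|\leq C\qquad\text{for }|c-x|\leq3L,\ s\leq t\leq T.
\end{equation}
Consider a point $c\in e^s\Z$ and a sign $\sigma'$ at which an alarm would violate cleanness. If $|c-x|>e^S$, let $t\leq T$ be maximal with $e^t\leq|c-x|$. Otherwise $\sigma'=-\sigma$, and we let $t=S$. In both cases $S\leq t\leq T$ and $|c-x|\leq3e^t$, and the last factor in \eqref{alt} is at most $2^\beta$ for $\lambda=1$. Hence
\[\PP_x^\sigma\big(Z^{\sigma'}(c;s,t)\geq K_t-C\big)\leq Ce^{s-t-K_t}.\]
For given $s,t$ there are $O(e^{t-s})$ such points $c$. The total probability is thus $O(S\sum_{t=S}^Te^{-K_t})$, which tends to $0$ by \eqref{param}.

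\medskip

\emph{Step 3: true alarms.}
We claim that with $\PP_x^\sigma$-probability at least $q-o(1)$, one of the points $c_s(x)$, $s\leq S$, is an alarm of sign $\sigma$. We may again assume \eqref{close}.

If $\beta>2$, then \eqref{alt} with $\lambda=-\gamma/\beta$ gives
\[\PP_x^\sigma\big(Z^\sigma(c_0(x);0,t)<\gamma t+C\big)\leq Ce^{-\gamma^2t/(2\beta)}.\]
The sum over $t\geq S$ tends to $0$, so $c_0(x)$ is an alarm with probability tending to one.

If $\beta=2$, then by \eqref{move}, outside an event of probability $O(T^2e^{-T^{1/3}})$,
\begin{equation}\label{grid}
\big|\log m^\sigma(c_s(x),t)-\log m^\sigma(x,t)\big|\leq T^{1/3}\qquad\text{for all }s\leq t\leq T.
\end{equation}
In that case $Z^\sigma(c_s(x);s,t)\geq X_s-X_t-2T^{1/3}$. It therefore suffices that
\[\max_{s\leq S}X_s-\max_{S\leq t\leq T}X_t\geq4T^{1/3}.\]
Since $S/T\to a$, Lemma \ref{lem:Z} bounds the lower limit of this probability from below by $\PP(\max_{[0,a]}W>\max_{[a,1]}W)=q$.

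\medskip

\emph{Step 4: counting.}
The estimates above are uniform in $x$, so we can integrate them using \eqref{campbell}. Each flag not counted in Step 1 can be charged to an error within $2L$ of the midpoint of its block. These errors lie in $[-2L,\ell+2L]$, which contains $(1+o(1))\eps\ell$ errors on average. Any error is charged at most five times. A clean error at distance more than $e^S$ from $L\Z$ is charged at most once. By Step 2 and $T-S\to\infty$, all but $o(\eps\ell)$ of the errors are of this kind on average. This bounds the number of flags.

If an error of this kind lies in a block and has a true alarm as in Step 3, then its block is flagged. By cleanness, the flag has the right sign and lies within $e^S\leq R$ of the error. The blocks cover a fraction $1-O(\eta)$ of $[0,\ell)$, so at least $(q-o(1))\eps\ell$ errors are found on average. \qed

\section{Upper bounds for arbitrary decoders}\label{sec:converse}

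We assume either that $\beta<2$ and $\eps R\to0$, or that $\beta=2$ and $a<1$. For $a=1$ the upper bound is trivial. We now put $T=\lfloor\log(1/\eps)\rfloor$ and $S=\lceil\log(2R)\rceil$, so that $T-S\to\infty$. Consider any decoder whose set $D=D_+\cup D_-$ satisfies $\E|D|\leq K\eps\ell$, with $K$ fixed. We count an error as found if it is within $R$ of $D$.

\subsection{Reduction to a single error}
Partition $\T$ into arcs with lengths in $[1/\eps,2/\eps]$. Let $k\to\infty$ be a parameter to be chosen. Call an arc overloaded if it contains more than $k$ flags, and delete all flags in such arcs. Let $n_B$ be the number of errors in the arc $B$ and its two neighbours. Remark \ref{rem:count} gives $\E n_B^2\leq C$. Only $O(\eps\ell)$ arcs come within $R$ of the window, and the expected number of overloaded arcs is at most $K\eps\ell/k$. By the Cauchy--Schwarz inequality, the expected number of errors in the window that are no longer found is at most
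\[\sum_B\E\big[n_B1_{\{B\text{ overloaded}\}}\big]\leq(C\eps\ell)^{1/2}(K\eps\ell/k)^{1/2}=o(\eps\ell),\]
where the sum is over those $O(\eps\ell)$ arcs. We may thus assume that, for every input, each arc of length $3/\eps$ contains at most $5k$ flags.

\medskip

Under $\PP_x^\sigma$, let $\omega'$ be formed from $\zeta$ in the same way as $\omega$, except that \emph{every} point of $\zeta$ may be deleted. We can couple them so that $\omega'=\omega$ with probability at least $1-\eps$. Now $D'=D(\omega')$ is a randomized function of $\zeta$ which does not involve $x$. By \eqref{campbell}, the fraction of errors found is at most
\begin{equation}\label{reduced}
o(1)+\sum_{\sigma}\frac{p_\sigma}\ell\int_0^\ell\PP_x^\sigma\big(\dist(x,D')\leq R\big)\dx x.
\end{equation}

\subsection{Change of measure}
For $\lambda>0$ and $t\leq T$, consider the event
\[\mathcal G_t=\big\{\mu^\sigma(I(x,2R))\leq\lambda\,m^\sigma(c_t(x),t)\big\}.\]

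\begin{lemma}\label{lem:flag}
For every $t\leq T$,
\[\frac1\ell\int_0^\ell\PP^\sigma_x\big(\dist(x,D')\leq R,\ \mathcal G_t\big)\dx x\leq Ck\lambda.\]
\end{lemma}

\begin{proof}
By \eqref{plant}, the integral equals the $\E_{N-\sigma}$-expectation of the $\mu^\sigma$-measure of the set of $x\in[0,\ell)$ for which both conditions hold. Split this set according to the value $c=c_t(x)$. At most $5k$ flags lie within $R$ of $[c,c+e^t)$. For each such flag $y$, consider those $x$ in this interval for which $|x-y|\leq R$ and $\mathcal G_t$ holds. This set is contained in $I(x,2R)$ for any of its elements $x$, so its measure is at most $\lambda m^\sigma(c,t)$. There are at most $2\ell e^{-t}$ values of $c$, and $\E_{N-\sigma}m^\sigma(c,t)\leq Ce^t$ by \eqref{null}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (3) for finite $N$]
With $\gamma$ as in Lemma \ref{lem:sub}, take $\lambda=e^{-\gamma(T-S)/2}$ and $k=\lambda^{-1/2}$. By that lemma and \eqref{move}, $\PP_x^\sigma(\mathcal G_T)\to1$ uniformly in $x$. Since $k\lambda\to0$, Lemma \ref{lem:flag} shows that \eqref{reduced} tends to $0$.
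\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main} (2) for finite $N$]
Take $\lambda=e^{-T^{1/3}}$ and $k=\lambda^{-1/2}$. Summing Lemma \ref{lem:flag} over $t\leq T$, we see that \eqref{reduced} is at most
\[o(1)+\sup_{x,\sigma}\PP_x^\sigma(\text{no $\mathcal G_t$ with $t\leq T$ holds}).\]
With probability tending to one, \eqref{grid} holds and, by Lemma \ref{lem:mass},
\[\mu^\sigma(I(x,2R))\leq e^{T^{1/3}}\max_{s\leq S}m^\sigma(x,s).\]
If in addition no $\mathcal G_t$ holds, then $\max_{s\leq S}X_s\geq\max_{t\leq T}X_t-3T^{1/3}$. By Lemma \ref{lem:Z}, the upper limit of the probability of this event is at most
\[\PP\Big(\max_{[0,a]}W=\max_{[0,1]}W\Big)=\frac2\pi\arcsin\sqrt a.\qedhere\]
\end{proof}

\subsection{The $\Sine$ process}\label{sec:infinite}
It remains to treat $N=\infty$. Fix $\eps,\ell,R$. As $N\to\infty$, the lifts of $(\omega,E_+,E_-)$ converge jointly in law to their $\Sine$ counterparts. The number of errors in the window is uniformly integrable by Remark \ref{rem:count}. The limiting processes a.s.\ avoid any given finite set.

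The decoder of Section \ref{sec:decoder} is the same for all $N$. It compares finitely many a.s.\ continuous local statistics with thresholds, and ties have probability zero because of $U$. Hence its expected numbers of flags and of found errors converge as $N\to\infty$. Choosing, for each $\eps$, a finite $N$ for which both differ from their limits by at most $\eps^2\ell$, we obtain Proposition \ref{prop:decoder} for $N=\infty$. The same argument, with Fatou's lemma for the found errors, proves the assertion in Remark \ref{rem:univ}.

Conversely, take any decoder for $N=\infty$. Move each flag to the nearest integer, and drop the flags at distance more than $R+1$ from the window. Every error in the window that was found is still found at resolution $R+1$. There are now finitely many possible outputs, so the decoder is a Borel map from configurations to a finite dimensional simplex of probability vectors. Such a map can be approximated in $L^1$ by continuous maps into the simplex. Apply a good continuous approximation to the lift of $\omega$, for $N$ finite and large. The resulting decoder raises at most $(K+1)\eps\ell$ flags on average. At resolution $R+1$, it finds on average at least as many errors as the original one, up to $\eps^2\ell$. The bounds for finite $N$ therefore pass to $N=\infty$. This completes the proof of Theorem \ref{thm:main}. \qed

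\section{Detection and error exponents}\label{sec:exp}

\subsection{Proof of Theorem \ref{thm:detect}}
Let $T=\lceil\log N\rceil$. By \eqref{plant}, the density of $\PP^\sigma$ with respect to $\PP_{N-\sigma}$ is $\mathcal L=\mu^\sigma(\T)/N$.

Let $\beta<2$. Proposition \ref{prop:laplace} and \eqref{shift} give $\E_x^\sigma m^\sigma(x,T)\leq CN$. By Lemma \ref{lem:sub} with $S=T$, $\mathcal L$ is therefore tight under $\PP^\sigma$. One minus the total variation distance equals $\E^\sigma\min(1,1/\mathcal L)$, which is thus bounded away from $0$.

Let $\beta\geq2$. Consider the event that $Z^\sigma(c;s,T)\geq T^{1/3}$ for some $s\leq T$ and some $c\in e^s\Z\cap[0,N)$. By \eqref{null}, its $\PP_{N-\sigma}$-probability is $O(Te^{-T^{1/3}})$. Its $\PP_x^\sigma$-probability tends to one. For $\beta>2$, this follows from the bound on $Z^\sigma(c_0(x);0,T)$ in Step 3 of Section \ref{sec:decoder}. For $\beta=2$, it follows from \eqref{grid} and Lemma \ref{lem:Z}, since $\max_{[0,1]}W>W_1$ a.s. \qed

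\subsection{Tilted measures}
We adapt three classical arguments from coding theory: Gallager's bound and the sphere-packing bound \cite{Gallager}, and Arimoto's converse \cite{Arimoto}. From now on $\sigma=+$, and we omit it from $m$ and $\mu$. Put $b=\sqrt{\beta/2}$, so that $\kappa=(1-b)^2$, and write $H(y,s)=\beta V_\zeta(y,e^s)$. Fix $\alpha>0$, scales $s_0<t$ with $\tau=t-s_0$, and a point $c$ with $|c-x|\leq e^t$. Define
\[\Q_x=\frac{e^{(\alpha-1)G}}{\E_x^+e^{(\alpha-1)G}}\PP_x^+,\qquad G=H(x,s_0)-H(c,t).\]
We also write $\Q_x[\cdot]$ for the expectation. By Proposition \ref{prop:laplace}, \eqref{g} and \eqref{shift}, the denominator is of order $e^{b^2(\alpha^2-1)\tau}$. In the same way, for bounded $\lambda$,
\begin{equation}\label{tilt}
\Q_x\big[e^{\lambda(H(y,s)-H(y',s'))}\big]\asymp e^{b^2(\lambda^2+2\alpha\lambda)(s'-s)}
\end{equation}
whenever $s_0\leq s\leq s'\leq t$, $|y-x|\leq e^s$ and $|y'-x|\leq e^{s'}$. In particular $G/\tau\to2\alpha b^2$ in $\Q_x$-probability as $\tau\to\infty$. Hence
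\begin{equation}\label{cost}
\frac1\tau\log\frac{\dx\Q_x}{\dx\PP_x^+}\to b^2(\alpha-1)^2\qquad\text{in $\Q_x$-probability.}
\end{equation}
We keep the sets $A_s$ for $s>s_0$, and redefine $A_{s_0}=I(x,e^{s_0})$.

\begin{lemma}\label{lem:dec}
Let $s_0\leq s\leq t$ and $0<\rho\leq1$, and let $\varpi$ be a probability measure on $A_s$. Let $F=\exp\sum_i\lambda_iH(y_i,s_i)$ with $|y_i-x|\leq e^{s_i}$. For bounded $\lambda$ and $\sum_i|\lambda_i|$,
\[\Q_x\Big[F\Big(\int e^{\lambda(H(y,s_0)-H(x,s))}\varpi(\dx y)\Big)^\rho\Big]\leq Ce^{\rho\lambda^2b^2(s-s_0)}\Q_x[F].\]
\end{lemma}

\begin{proof}
The density of $\Q_x$ has the same form as $F$, so it suffices to prove this under $\PP^+_x$. By Jensen's inequality for the measure biased by $F$, we may take $\rho=1$ and $\varpi=\delta_y$. Apply Proposition \ref{prop:laplace}. The cross terms $g(y-y_i,e^{s_0}+e^{s_i})-g(x-y_i,e^s+e^{s_i})$ are $O(1)$ by \eqref{g}. So is the shift $g(y-x,e^{s_0})-g(0,e^s)$ from \eqref{shift}. The remaining quadratic term is $\lambda^2b^2(s-s_0)+O(1)$.
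\end{proof}

\subsection{Proof of Theorem \ref{thm:exp}}
\emph{Lower bounds on $q_N(R)$.}
Take $t=\lceil\log N\rceil$ and $c=x$. Choose $\hat x$ at random from the grid $e^{s_0}\Z\cap[0,N)$, with probability proportional to $e^{H(\hat x,s_0)/b}$. Let $y_0=c_{s_0}(x)$, and let $J_s$ be the sum of $e^{(H(y,s_0)-H(y_0,s_0))/b}$ over the $O(e^{s-s_0})$ grid points $y\in A_s$. Apply Lemma \ref{lem:dec} with $\lambda=1/b$ and $F=e^{-\rho(H(y_0,s_0)-H(x,s))/b}$. With \eqref{tilt}, this gives
\begin{equation}\label{gallager}
\Q_x[J_s^\rho]\leq Ce^{\rho(2+\rho-2\alpha b)(s-s_0)}.
\end{equation}

For $2<\beta\leq8$, take $s_0=0$, $\alpha=1$ and $\rho=b-1\in(0,1]$, so that $\Q_x=\PP^+_x$. Given $\zeta$, the probability that $|\hat x-x|>R$ is at most
\[\min\Big(1,\sum_{s\geq\log R}J_s\Big)\leq\sum_{s\geq\log R}J_s^\rho.\]
By \eqref{gallager}, $1-q_N(R)\leq CR^{-\kappa}$.

For $\beta<2$, take $s_0=\lfloor\log R\rfloor$, $\alpha=1/b$ and any small $\rho>0$. Then \eqref{gallager} shows that $J=\sum_sJ_s\leq e^{2\rho\tau}$ with $\Q_x$-probability tending to one. Given $\zeta$, we have $\hat x=y_0$ with probability $1/J$, and $|y_0-x|\leq R$. By \eqref{cost}, $q_N(R)\geq e^{-(\kappa+2\rho+o(1))\tau}$. Since $\tau=\log(N/R)+O(1)$ and $\rho$ is arbitrary, this is the lower bound in (1).

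\medskip

\emph{Upper bound on $q_N(R)$ for $\frac12\leq\beta<2$.}
Take $s_0=0$, $t=\lceil\log N\rceil$, $\alpha=1$ and $\rho=1/b-1\in(0,1]$. By \eqref{dom}, Lemma \ref{lem:dec} and Proposition \ref{prop:laplace},
\[\E_x^+\mu(A_s)^\rho\leq C\,\E_x^+m(x,s)^\rho\asymp N^\rho\Big(\frac{e^s}N\Big)^{\rho(1-(1+\rho)b^2)}=N^\rho\Big(\frac{e^s}N\Big)^{\rho(1-b)}.\]
Summing over $s$ gives $\E_x^+\mu(I(x,2R))^\rho\leq CN^\rho(R/N)^{\rho(1-b)}$. For any estimator,
\[\mu(I(\hat x,R))^{1+\rho}\leq\int_\T\mu(I(x,2R))^\rho\mu(\dx x).\]
By \eqref{plant} and Jensen's inequality, its probability of success is
\[\frac1N\E_{N-1}\mu(I(\hat x,R))\leq\frac1N\Big(\int_\T\E_x^+\mu(I(x,2R))^\rho\dx x\Big)^{b}\leq C\Big(\frac RN\Big)^{\kappa}.\]

\medskip

\emph{Upper bound on $q_N(R)$ for $\beta>2$.}
Take $s_0=0$, $t=\lceil\log R+\sqrt{\log R}\rceil$ and any $0<\alpha<1/b$. Disjoint arcs $B=[c,c+e^t)$ cover all but a fraction $o(1)$ of $\T$. For $x\in B$, define $\Q_x$ using this $c$, and put
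\[\nu(\dx y)=e^{\alpha(H(y,0)-H(c,t))-(1+\alpha^2b^2)t}\dx y.\]
By \eqref{plant} and \eqref{dom}, we have $\Q_x(\dx\zeta)\,\dx x\leq C\,m(c,t)\,\nu(\dx x)\,\PP_{N-1}(\dx\zeta)$ for $x\in B$. As in the proof of Lemma \ref{lem:flag}, it follows that for every estimator and every $\delta>0$,
\[e^{-t}\int_B\Q_x\big(|\hat x-x|\leq R,\ \nu(I(x,2R))\leq\delta\big)\dx x\leq C\delta.\]
Lemma \ref{lem:dec} with $\lambda=\alpha$ and \eqref{tilt} give
\[\Q_x[\nu(A_s)^\rho]\leq Ce^{-\rho(1-(1+\rho)\alpha^2b^2)(t-s)}.\]
Choose $\rho$ so small that $(1+\rho)\alpha^2b^2<1$, and sum over $s\leq\lceil\log(2R)\rceil$. We find that $\nu(I(x,2R))\to0$ in $\Q_x$-probability. Thus every estimator fails with $\Q_x$-probability tending to one, on average over $x\in B$. By \eqref{cost},
\[1-q_N(R)\geq R^{-b^2(1-\alpha)^2-o(1)}.\]
Letting $\alpha\uparrow1/b$ completes the proof. \qed

\end{document}
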